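\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{informal}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\wa}{\mathbf a}
\newcommand{\den}[1]{\langle #1\rangle}

\title{Large Holes in Sinai Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Sinai billiards, with finite or infinite horizon, that have a hole of arbitrary size and position in the boundary of the table. For every such hole we prove an alternative. Either particles escape at least as fast as the least unstable surviving trajectories diverge, or the probability of surviving $n$ collisions is asymptotic to $c_nn^Ke^{-\rho n}$ with a positive periodic sequence $c_n$. In the second case the surviving particles have limiting distributions, and $\rho$ is the infimum of the Lyapunov exponent minus the entropy over trapped invariant measures. No smallness, Markov or irreducibility condition is imposed. As an application we prove the Gaspard--Nicolis formula for the diffusion coefficient of the periodic Lorentz gas.
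\end{abstract}

\tableofcontents

\section{Introduction}

In an open billiard a particle is removed when it hits a prescribed part of the boundary, called the hole. Such systems model rooms in acoustics, optical cavities and atom traps. The quantity that one measures is the fraction of particles still inside at a given time.

There are two ways to pass to a limit in this problem. The first is to shrink the hole and to watch the system for a time inversely proportional to its size. Bunimovich and Su \cite{BS} proved that the visits to a hole in the boundary then become Poissonian for a wide class of planar hyperbolic billiards, and they later obtained rates of convergence \cite{BS2}. The second way is to keep the hole fixed, as an experiment does, and to let time tend to infinity. Three questions then arise. How does the survival probability decay? Do the surviving particles have a limiting distribution? Is the escape rate equal to the Lyapunov exponent minus the entropy of the trapped dynamics, as predicted in \cite{KG,ER}?

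For Sinai billiards these questions were answered for sufficiently small holes by Demers, Wright and Young \cite{DWY1,DWY2} and by Demers \cite{D}. They are also understood when the trapped trajectories form a horseshoe that stays away from tangencies and from the edges of the hole \cite{BR,LM}. For large holes the recent survey \cite[\S5.6.1]{DL2} offers results only under a sparseness assumption. The difficulty is that an open system with a large hole is not a perturbation of the closed one. Almost all of the mass may be lost at every step, and the trapped set need not be Markov or transitive.

This paper treats holes of any size. Informally, our result is the following; the precise statement is Theorem~\ref{thm}.

\begin{informal}
Consider a Sinai billiard with an arbitrary hole in its boundary. If particles escape more slowly than the least unstable surviving trajectories diverge, then the survival probability has exact asymptotics, the surviving particles have limiting distributions, and the escape rate formula holds.
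\end{informal}

We point out four features of this result.
\begin{enumerate}
\item The hypothesis does not restrict the size of the hole. It holds for small holes, and it also holds for holes that cover all but an arbitrarily small part of the boundary (Section~\ref{sec:app}).
\item The hypothesis has a dynamical meaning. It says that entropy gives some trapped invariant measure an advantage over every single surviving trajectory (Corollary~\ref{cor}). It cannot be dropped from the escape rate formula (Remark~\ref{rem:sharp}).
\item Trapped trajectories may accumulate on tangencies and on the edges of the hole, and the horizon may be infinite.
\item The theorem applies to a long slab of a Lorentz gas with absorbing ends. This gives a proof of the Gaspard--Nicolis formula \cite{GN,GB}, which expresses the diffusion coefficient through Lyapunov exponents and entropy (Theorem~\ref{thm:GN}).
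\end{enumerate}
When the hypothesis fails we obtain bounds on the escape rate, but no exact asymptotics. Billiards with focusing components are not considered.

Section~\ref{sec:def} contains the definitions, the main statements and an outline of the argument. Sections~\ref{sec:geo}--\ref{sec:concl} contain the proof of Theorem~\ref{thm}. Applications are given in Section~\ref{sec:app}.

\section{Definitions, Main Results, and Outline of the Proofs}\label{sec:def}

\subsection{Notation, definitions and statements}

We use the following conventions.
\begin{enumerate}
\item The letters $C,c$ denote positive constants that depend only on the table and the hole. A constant $C_n$ may also depend on $n$.
\item The relation $a\asymp b$ means $ca\le b\le Ca$.
\item The length of a curve in the phase space is the length of its projection to the $r$-axis.
\end{enumerate}

\begin{definition}[Sinai billiards]
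The table $Q$ is the torus $\mathbb T^2$ with finitely many disjoint closed convex scatterers removed. Their boundaries are $C^3$ and have curvature $\K>0$. The phase space is $\M=\partial Q\times[-\pi/2,\pi/2]$, with coordinates $(r,\phi)$. The billiard map $f$ preserves the probability $d\mu=\mathrm{const}\cdot\cos\phi\,dr\,d\phi$. The free path $\tau$ is at least $\tau_{\min}>0$ and may be unbounded. We put $S_0=\{\phi=\pm\pi/2\}$ and let $S$ be the closure of $S_0\cup f^{-1}S_0$.
\end{definition}

\begin{definition}[Holes and survival]
A hole is a set $H=G\times[-\pi/2,\pi/2]$, where $G\subset\partial Q$ is a finite union of closed arcs. The set $G$ may contain the whole boundary of a scatterer. Let
\[
\M_n=\{x:\ f^kx\notin H\cup S_0\ \text{ for }0\le k\le n\},\qquad
\mu_n=\frac{f^n_*(\mu|_{\M_n})}{\mu(\M_n)} .
\]
The lower and upper escape rates $\underline\rho\le\overline\rho$ are the lower and upper limits of $-\frac1n\log\mu(\M_n)$.
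\end{definition}

\begin{definition}[Least instability and trapped measures]
The least instability of surviving trajectories is
\[
\chi=\liminf_{n\to\infty}\frac1n\inf_{x\in\M_n}\log\|D_xf^n\|\in(0,\infty].
\]
An invariant probability $\nu$ is \emph{trapped} if its support is disjoint from $H\cup S$. Let $h(\nu)$ be its entropy and $\lambda(\nu)$ the integral of its positive Lyapunov exponent. We put
\[
\rho_*=\inf\{\lambda(\nu)-h(\nu):\ \nu\text{ is trapped}\}.
\]
The infimum of the empty set is $\infty$.
\end{definition}

\begin{theorem}[Escape through an arbitrary hole]\label{thm}
Suppose that
\begin{equation}\label{gap}
\underline\rho<\chi .
\end{equation}
Then $\underline\rho=\overline\rho=:\rho$. There are integers $K\ge0$, $p\ge1$ and positive numbers $c_j$, $j\in\mathbb Z/p\mathbb Z$, with the following properties.
\begin{enumerate}[(i)]
\item We have
\[
\mu(\M_n)=n^Ke^{-\rho n}\big(c_{n\bmod p}+O(1/n)\big).
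\]
If $K=0$, the term $O(1/n)$ is exponentially small.
\item As $n\to\infty$ with $n\equiv j\pmod p$, the measures $\mu_n$ converge weakly to a probability $\nu_j$. It gives no mass to $H\cup S$, and
\[
f_*(\nu_j|_{\M_1})=e^{-\rho}\,\frac{c_{j+1}}{c_j}\,\nu_{j+1}.
\]
\item The escape rate formula $\rho=\rho_*$ holds.
\end{enumerate}
\end{theorem}

\begin{corollary}[All holes]\label{cor}
For every hole,
\[
\min\{\chi,\rho_*\}\le\underline\rho\le\overline\rho\le\rho_* .
\]
Condition \eqref{gap} holds if and only if $\lambda(\nu)-h(\nu)<\chi$ for some trapped measure $\nu$. The escape rate exists and equals $\rho_*$ whenever $\rho_*\le\chi$.
\end{corollary}

Every trapped measure satisfies $\lambda(\nu)\ge\chi$. So, under \eqref{gap}, the measures that nearly attain $\rho_*$ have entropy bounded away from zero. The constants $K$ and $p$ are needed because we do not assume that the trapped dynamics is mixing.

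\subsection{Earlier work and how our result differs}

\begin{enumerate}
\item The papers \cite{BS,BS2} describe the limit in which the hole shrinks. They do not determine the decay of $\mu(\M_n)$ for a fixed hole.
\item Fixed holes are treated in \cite{DWY1,DWY2,D}, and a linear response for such holes is proved in \cite{Can}. These papers require the hole to be small enough for the mixing properties of the closed billiard to persist. Under that assumption $K=0$ and $p=1$. Our proof of Theorem~\ref{thm} does not use mixing of the closed billiard.
\item Demers and Liverani \cite{DL1,DL2} allow large holes if they are sparse, so that the billiard has time to mix between successive encounters with them. Here the hole acts at every collision.
\item A gap between the pressure and the weight of a single orbit is a classical hypothesis in dimension one \cite{HK}. Liverani and Maume-Deschamps \cite{LMD} used it for interval maps with holes. Baladi and Demers \cite{BD} used a pressure gap, together with small H\"older exponents, for geometric potentials on closed billiards. Condition \eqref{gap} is of this type, and the choice of exponents below is borrowed from that line of work.
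\item Our two seminorms and the matching of nearby curves follow the scheme of Demers and Zhang \cite{DZ}. We apply it to functions on the standard pairs of Chernov and Dolgopyat (see \cite[Chapter~7]{CM}) rather than to distributions. This space is closed under nonlinear operations, which lets us describe the peripheral spectrum without irreducibility.
\end{enumerate}

\subsection{Informal outline of the proof of Theorem \ref{thm}}

\begin{enumerate}
\item In Section~\ref{sec:geo} we decompose $\mu$ into densities on unstable manifolds. Two such manifolds with a long common past are exponentially close.
\item In Section~\ref{sec:short} we show that the surviving descendants of a very short curve have total weight at most about $e^{-\chi n}$. This uses no information on the size of the hole.
\item In Section~\ref{sec:LY} we let the open dynamics act on H\"older functions of curves. Under \eqref{gap} this operator is quasi-compact.
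\item In Section~\ref{sec:spec} we show that its leading eigenvalues are $e^{-\rho}$ times roots of unity. This gives (i) and (ii).
\item In Section~\ref{sec:concl} we trim the ends of all curves. The trimmed dynamics stays away from the singularities and has nearly the same escape rate. This gives (iii).
\end{enumerate}

\section{Cells, routes and pairs}\label{sec:geo}

\subsection{Standard facts}

We use the following facts from \cite[Chapters 3--5]{CM}. For a large $k_0$ the phase space is divided into the homogeneity strips $\{|\phi|<\pi/2-k_0^{-2}\}$ and
\[
\{\pi/2-k^{-2}<\pm\phi<\pi/2-(k+1)^{-2}\},\qquad k\ge k_0.
\]
We call $k$ the \emph{depth} of the strip, and give the central strip depth $k_0$. The function $\log\cos\phi$ is $\frac13$-H\"older on each strip, with a uniform constant.

\begin{enumerate}[(F1)]
\item A tangent vector is \emph{unstable} if $d\phi/dr=\K+b\cos\phi$ with $0\le b\le1/\tau_{\min}$. Its image is unstable, and
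\begin{equation}\label{jac}
J:=\Big|\frac{dr_1}{dr}\Big|=\frac{\cos\phi+\tau(2\K+b\cos\phi)}{\cos\phi_1},\qquad
b_1=\Big(\tau+\frac{\cos\phi}{2\K+b\cos\phi}\Big)^{-1}.
\end{equation}
There is $\Lambda>1$ such that $|\partial b_1/\partial b|\le\Lambda^{-2}$ and, along unstable vectors,
$|dr_n/dr_0|\asymp\|D_xf^n\|\ge c\Lambda^n$.
If the $n$-th image of a vector is vertical, then its slopes at times $0,\dots,n-1$ lie in $[-C,-c]$, and its norm grows by at most a factor $C$ up to time $n$.

\item All entries of $Df$ are negative. Every point of $S\setminus S_0$ lies on a continuous decreasing curve in $S$ whose ends are on $S_0$. For each $m$, the free path takes a value in $[m,m+1)$ on at most $C$ components of $\M\setminus S$. It varies by at most $C$ on each component, and $\cos\phi_1\le C\tau^{-1/2}$.

\item Almost every point lies on a \emph{homogeneous unstable manifold}. This is an unstable curve $W$ such that, for all $k\ge0$, the map $f^{-k}$ is smooth on $W$ and $f^{-k}W$ lies in one strip. The conditional measure of $\mu$ on $W$ is $g\,dr$, where
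\begin{equation}\label{srb}
\frac{g(x)}{g(y)}=\prod_{k\ge1}\frac{J(f^{-k}y)}{J(f^{-k}x)},\qquad
\Big|\log\frac{g(x)}{g(y)}\Big|\le C\,d(x,y)^{1/3}.
\end{equation}
The points within distance $\epsilon$ of an end of their maximal homogeneous unstable manifold have measure at most $C\epsilon$.
\end{enumerate}

\subsection{Cells}

Cut $\partial Q$ into finitely many short open arcs, and include the endpoints of $G$ among the cut points. A \emph{box} is the intersection of a strip with $(\text{arc})\times(-\pi/2,\pi/2)$. Each box lies in $H$ or is disjoint from it. A \emph{cell} is a nonempty set
\[
a=D\cap R\cap f^{-1}R',
\]
where $R,R'$ are boxes and $D$ is a component of $((\text{arc of }R)\times(-\pi/2,\pi/2))\setminus S$. The depth of $a$ is the depth of $R'$. Cells are open and disjoint. Let $E$ be the complement of their union. It is a closed null set containing $S$ and $\partial H$.

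\begin{lemma}\label{cells}
Let $W$ be an unstable curve in a box, and put $j_a=\sup_{W\cap a}1/J$.
\begin{enumerate}[(a)]
\item Each nonempty set $W\cap a$ is an arc. A point of this arc at distance at least $\epsilon$ from its ends is at distance at least $c\epsilon$ from $E$.
\item We have $\sum_aj_a^{9/10}\le C$. The sum of $j_a$ over cells of depth greater than $k$ is at most $Ck^{-1/5}$.
\item The points of $W$ within distance $\epsilon$ of $E$ have total length at most $C\epsilon^{1/10}$.
\item Suppose that the image of an unstable curve lies in one strip and has length at least $\epsilon$. Then the depth of this strip, and $\tau$ and $J$ on the curve, are bounded in terms of $\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x,y\in a$, and let both coordinates of $y$ exceed those of $x$. We claim that the rectangle with opposite corners $x,y$ lies in $a$. It lies in $R$. By (F2), a point of $S$ in it would belong to a decreasing curve in $S$ that separates $x$ from $y$. So it lies in $D$. The entries of $Df$ are negative, so $f$ maps it into the rectangle spanned by $fy$ and $fx$. The latter lies in $R'$. Indeed, trajectories from $D$ miss an arc of definite length on the far side of the scatterer that they hit, so the image cannot leave a short arc and return to it from the other side. This proves the claim, and (a) follows because the slope of $W$ lies in $[c,C]$.

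(b) On a cell of depth $k$ with $\tau\asymp m$ we have $j_a\le Ck^{-2}m^{-1}$ by \eqref{jac}, and $k\ge cm^{1/4}$ by (F2). Hence
\[
\sum_aj_a^{9/10}\le C\sum_{m\ge1}m^{-9/10}\sum_{k\ge cm^{1/4}}k^{-9/5}\le C\sum_{m\ge1}m^{-11/10}.
\]
The second assertion follows from the first and from $j_a\le Ck^{-2}$.

(c) The arc $W\cap a$ has length at most $Cj_a$. By (a) and (b), the length in question is at most
$C\sum_a\min\{\epsilon,j_a\}\le C\epsilon^{1/10}\sum_aj_a^{9/10}$.

(d) An unstable curve in a strip of depth $k$ has length at most $Ck^{-3}$. Now use (F2) and \eqref{jac}.
\end{proof}

\subsection{Trajectories with a common route}

Two orbit segments $x_0,\dots,x_N$ and $x_0',\dots,x_N'$ have the same \emph{route} if they can be lifted to the plane so that they hit the same scatterers, and $x_k,x_k'$ lie in the same strip for each $k$. We attach unstable vectors to $x_0$ and $x_0'$ and transport them by $Df$.

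\begin{lemma}\label{route}
There is $\theta\in(0,1)$ such that, for any two segments with the same route,
\[
d(x_k,x_k')\le C(\theta^k+\theta^{N-k})\quad(k\le N),\qquad
\Big|\log\frac{J(x_k)}{J(x_k')}\Big|\le C(\theta^k+\theta^{N-k})\quad(k<N).
\]
If $x_N$ and $x_N'$ have the same coordinate $r$, the terms $\theta^{N-k}$ can be omitted.
\end{lemma}

\begin{proof}
Let $q_k,v_k,n_k$ be the collision points, the outgoing velocities and the normals pointing into the table. Put
\[
e_k=q_k'-q_k,\quad w_k=v_k'-v_k,\quad \omega_k=\cos\phi_k+\cos\phi_k',\quad
A_k=\langle w_k,e_k\rangle,\quad D_k=|w_k|^2+\omega_k|e_k|^2 .
\]
A free flight gives
\[
\langle w_k,e_{k+1}-e_k\rangle=\tfrac12(\tau_k+\tau_k')|w_k|^2 .
\]
At a collision $v_k-v_{k-1}=2\cos\phi_k\,n_k$. Strict convexity therefore gives
\[
\langle w_k-w_{k-1},e_k\rangle=2\cos\phi_k'\langle n_k',e_k\rangle-2\cos\phi_k\langle n_k,e_k\rangle\ge c\,\omega_k|e_k|^2 .
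\]
Thus the bounded sequence $A_k$ is nondecreasing, and $D_k\le C(A_{k+1}-A_{k-1})$.

We next show that
\begin{equation}\label{AD}
|A_k|\le CD_k,\qquad d(x_k,x_k')^3\le CD_k ,
\end{equation}
and omit the index $k$. The two points lie in one strip, so $|\phi-\phi'|\le C\omega$. Comparing the normals gives $|e|\le C(|w|+\omega)$. Also $|\phi-\phi'|\le C(|w|+|e|)$. These bounds imply the second inequality in \eqref{AD}. For the first we may assume $|w|\le1$. The vector $w$ then makes an angle $O(|w|)$ with the line $v^\perp$. A unit vector on that line has tangential component $\pm\cos\phi$, and the normal component of $e$ is $O(|e|^2)$. Hence
\[
|A|\le C|w||e|(\omega+|e|+|w|)\le C|w||e|(\omega+|w|)\le CD .
\]

It follows that $|A_k|\le C(A_{k+1}-A_{k-1})$. If $A_{k+1}\le0$, this gives $|A_{k+1}|\le\frac C{C+1}|A_{k-1}|$. If $A_{k-1}\ge0$, it gives $A_{k-1}\le\frac C{C+1}A_{k+1}$. So the negative values of $A_k$ decay exponentially forward from time $0$, and the positive values decay backward from time $N$. The bound on $d(x_k,x_k')$ now follows from \eqref{AD}. If $e_N=0$, then $A_N=0$ and there are no positive values. In this case also $|w_N|=|w_{N-1}|$, which covers $k=N$.

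Finally, $|\tau_k-\tau_k'|\le|e_k|+|e_{k+1}|$. By (F1),
\[
|b_{k+1}-b_{k+1}'|\le\Lambda^{-2}|b_k-b_k'|+C\big(d(x_k,x_k')+d(x_{k+1},x_{k+1}')\big).
\]
The logarithm of the numerator of $J$ is Lipschitz in $(\tau,r,\phi,b)$, and the logarithm of its denominator is $\frac13$-H\"older on strips. The bound on $J$ follows after increasing $\theta$.
\end{proof}

\subsection{Pairs}

Call a homogeneous unstable manifold \emph{typical} if the following holds for each $N$ and each interval with rational endpoints over which it extends: the manifolds that extend over this interval, and have the same route during the last $N$ steps, fill a set of positive measure. There are only countably many intervals and routes, so almost every manifold is typical. By invariance of $\mu$, almost every manifold also has all homogeneous components of its forward images on typical manifolds. We keep only these manifolds.

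\begin{definition}[Pairs]
A \emph{pair} is $\ell=(W,g)$, where $W$ is an open arc of a retained manifold, $W$ lies in a box outside $H$, and $g$ is a positive function on $W$ satisfying \eqref{srb}. We write $|\ell|$ for the length of $W$, and put $\den\ell=\sup_Wg$ and $m_\ell=g\,dr$. For $t>0$ we put $t\ell=(W,tg)$. A \emph{subpair} is the restriction of $\ell$ to a subarc, which may be empty.
\end{definition}

By \eqref{srb}, $g\asymp\den\ell$ on $W$. Box boundaries cut a homogeneous manifold into boundedly many arcs. So (F3) gives a decomposition
\begin{equation}\label{disint}
\mu|_{\M\setminus H}=\int m_\ell\,d\Pi(\ell),\qquad\den\ell=1,
\end{equation}
in which the measure $\Pi$ is finite. To see this, note that $\int\min\{\epsilon,|\ell|\}\,d\Pi\le C\epsilon$, divide by $\epsilon$, and let $\epsilon\to0$.

A \emph{word} of length $n$ is a sequence $\wa=(a_0,\dots,a_{n-1})$ of cells all of whose boxes lie outside $H$. Restrict $m_\ell$ to the points with $f^kx\in a_k$ for all $k<n$, and push it forward by $f^n$. By Lemma~\ref{cells}(a), the result is a pair or is empty. We denote it by $\ell_\wa$.

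\begin{lemma}\label{close}
After increasing $\theta$, there is $C_0$ with the following property. Let $(W,g)$ and $(W',g')$ lie over the same interval and have the same route during the last $N$ steps. Then the vertical distance between $W$ and $W'$, and the oscillation of $\log(g/g')$ as a function of $r$, are at most $C_0\theta^N$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{route}. For the second, write \eqref{srb} for both curves and the same two values of $r$. For the factors with $k\le N/2$, apply Lemma~\ref{route} to points of $W$ and $W'$ with the same $r$. This gives errors $C\theta^{N-k}$. For $k>N/2$, apply it to two points of the same curve, which have a common infinite past. This gives errors $C\theta^k$. The total is $O(\theta^{N/2})$.
\end{proof}

Two pairs as in Lemma~\ref{close} are called \emph{$N$-close} if, in addition, $|\log(g/g')|\le C_0\theta^N$. This can always be achieved by multiplying $g'$ by a constant.

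\section{Short curves}\label{sec:short}

For a pair $\ell$ define
\[
Z_n(\ell)=\frac1{\den\ell}\sum_{\wa}\den{\ell_\wa},\qquad
Y_n(\ell)=\frac{m_\ell(\M_n)}{\den\ell},
\]
where $\wa$ runs over words of length $n$. Let $Z_n$ and $Y_n$ be the suprema over all pairs. Lemma~\ref{cells}(b) gives $Z_1\le C$, and clearly $Z_{n+m}\le Z_nZ_m$. So the limit
\[
Z=\lim_{n\to\infty}Z_n^{1/n}=\inf_nZ_n^{1/n}
\]
exists. By \eqref{disint},
\begin{equation}\label{PYZ}
\mu(\M_n)\le CY_n\le CZ_n .
\end{equation}

\begin{lemma}\label{short}
Let $\vartheta_0>e^{-\chi}$. For every large $n$ there is $\delta_n>0$ such that $Z_n(\ell)\le\vartheta_0^n$ whenever $|\ell|\le\delta_n$.
\end{lemma}

\begin{proof}
Fix $n$. By Lemma~\ref{cells}(b), the words that contain a cell of depth greater than $k_1$ contribute at most $C_nk_1^{-1/5}$ to $Z_n(\ell)$. Choose $k_1$ so that this is at most $\vartheta_0^n/2$. Let $X\subset W$ be the set of points that follow one of the remaining words, and let $W^*$ be the smallest arc containing $X$.

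We show by induction on $k\le n$ that $f^k$ is smooth on $W^*$, and that $f^kW^*$ is as short as we wish when $\delta_n$ is small. Suppose that this holds for some $k<n$. The rays issued from $f^kX$ have bounded free paths, and they hit the next scatterer at an angle bounded away from tangency. Suppose that one of them hits the scatterer $B$ in the plane. Then all rays from $f^kW^*$ meet $B$ transversally. Any scatterer that they meet earlier is met almost tangentially, because the first ray misses it. Hence all rays from $f^kX$ hit $B$ first. The rays between two of them fill a thin region that is too narrow to contain a scatterer, and no scatterer crosses its boundary. So these rays also hit $B$ first. Thus $f$ is smooth on $f^kW^*$ with bounded derivative, and the induction step is complete.

Each of the short monotone curves $f^kW^*$, $1\le k\le n$, lies in strips of bounded depth. It therefore crosses at most one vertical and one horizontal box boundary. So at most $2n+1$ words occur on $X$. By (F1), each contributes at most $C\sup_{\M_n}\|Df^n\|^{-1}$. By the definition of $\chi$, their total contribution is at most $\vartheta_0^n/2$ for large $n$.
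\end{proof}

\begin{lemma}\label{recursion}
Let $\vartheta_0>e^{-\chi}$. For every large $m$, all $n$ and all pairs $\ell$,
\begin{equation}\label{rec}
Z_{n+m}(\ell)\le\vartheta_0^mZ_n(\ell)+C_mY_n(\ell).
\end{equation}
Under \eqref{gap} we have $Z>e^{-\chi}$ and $\limsup Y_n^{1/n}=Z$.
\end{lemma}

\begin{proof}
We have $\den\ell Z_{n+m}(\ell)=\sum_\wa\den{\ell_\wa}Z_m(\ell_\wa)$. If $|\ell_\wa|\le\delta_m$, we use Lemma~\ref{short}. Otherwise $\den{\ell_\wa}$ is at most $C/\delta_m$ times the mass of $\ell_\wa$. This gives \eqref{rec}.

Under \eqref{gap}, \eqref{PYZ} gives $Z\ge e^{-\underline\rho}>e^{-\chi}$. Choose $\vartheta_0<Z$. Iterating \eqref{rec} gives $Z\le\max\{\vartheta_0,\limsup Y_n^{1/n}\}$, and the last assertion follows.
\end{proof}

\section{Quasi-compactness}\label{sec:LY}

In this section and the next we assume \eqref{gap}. Choose, in this order, $\vartheta_0$, a small $\beta\in(0,1)$, $\kappa$ and $\vartheta$ so that
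\[
e^{-\chi}<\vartheta_0<Z,\qquad \vartheta_0^{1-\beta}<Z,\qquad
\kappa=\theta^{\beta/10},\qquad \max\{\vartheta_0^{1-\beta},\kappa Z\}<\vartheta<Z .
\]
The exponent $\beta$ depends on the hole and may be very small.

Consider complex functions $u$ on the set of pairs, with $u(\emptyset)=0$ and $u(t\ell)=t\,u(\ell)$ for $t>0$. Put
\[
|u|_0=\sup_\ell\frac{|u(\ell)|}{\den\ell},\qquad
[u]_1=\sup\frac{|u(\ell)-u(\ell')|}{\den\ell\,(|\ell|-|\ell'|)^\beta},\qquad
[u]_2=\sup\frac{|u(\ell)-u(\ell')|}{\den\ell\,\kappa^N}.
\]
In $[u]_1$ the supremum is over proper subpairs $\ell'$ of $\ell$, including the empty one. In $[u]_2$ it is over all $N\ge0$ and all $N$-close pairs. Let $\B$ be the Banach space of functions for which these three quantities are finite. The open dynamics acts on it by
\[
\R^nu(\ell)=\sum_{\wa}u(\ell_\wa),\qquad\text{so that}\qquad |\R^nu|_0\le Z_n|u|_0 .
\]
For a Lipschitz function $\psi$ on $\M$ put $u_\psi(\ell)=\int\psi\,dm_\ell$. Then $u_\psi\in\B$ by Lemma~\ref{close}, and
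\begin{equation}\label{corr}
\R^nu_\psi(\ell)=\int_{\M_n}\psi\circ f^n\,dm_\ell,\qquad
\int_{\M_n}\psi\circ f^n\,d\mu=\int\R^nu_\psi\,d\Pi .
\end{equation}
We write $u_1$ for the case $\psi\equiv1$. Thus $|\R^nu_1|_0=Y_n$.

\begin{lemma}\label{LY}
The operator $\R$ is bounded on $\B$. For all large $n$,
\begin{align}
[\R^nu]_1&\le C\vartheta_0^{(1-\beta)n}[u]_1+C_n|u|_0,\label{LY1}\\
[\R^nu]_2&\le Z_n\kappa^n[u]_2+C_n\big([u]_1+|u|_0\big).\label{LY2}
\end{align}
\end{lemma}

\begin{proof}
We begin with \eqref{LY1}. Let $\ell'$ be a subpair of $\ell$. Put $t=|\ell|-|\ell'|$ and $t_\wa=|\ell_\wa|-|\ell'_\wa|$. If $t>\delta_n$, then
\[
|\R^nu(\ell)-\R^nu(\ell')|\le2Z_n\delta_n^{-\beta}t^\beta\den\ell|u|_0 .
\]
Let $t\le\delta_n$. We have $t_\wa>0$ only for words that occur on one of the two arcs removed from $\ell$. Lemma~\ref{short} and conservation of mass give
\[
\sum_{t_\wa>0}\den{\ell_\wa}\le C\vartheta_0^n\den\ell,\qquad
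\sum_\wa\den{\ell_\wa}t_\wa\le C\den\ell\,t .
\]
By H\"older's inequality,
\[
|\R^nu(\ell)-\R^nu(\ell')|\le[u]_1\sum_\wa\den{\ell_\wa}t_\wa^\beta\le C[u]_1\vartheta_0^{(1-\beta)n}\den\ell\,t^\beta .
\]
This proves \eqref{LY1}. For arbitrary $n$ the same argument applies with $Z_n$ in place of $\vartheta_0^n$.

We prove \eqref{LY2} for all $n\ge1$, which will also complete the proof that $\R$ is bounded. Let $\ell=(W,g)$ and $\ell'=(W',g')$ be $N$-close, and put $\epsilon=C_0\theta^N$. For each word, $\ell_\wa$ and $\ell'_\wa$ lie in the same box. Let $\tilde\ell_\wa$ and $\tilde\ell'_\wa$ be their restrictions to the intersection of their two intervals.

\emph{The unmatched parts.} Let $C_1$ be a large constant. Call a point $x\in W$ with word $\wa$ good if it is at distance at least $C_1\epsilon$ from the ends of $W$, and $d(f^kx,E)\ge C_1\epsilon$ for all $k<n$. Apply Lemma~\ref{cells}(c) to the descendants of $\ell$ at times $k<n$. It shows that the surviving points that are not good have mass at most $C_n\den\ell\epsilon^{1/10}$.

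Let $x$ be good, and follow the level curve of $r\circ f^n$ through $x$. By (F1), this curve is decreasing with slope in $[-C,-c]$, and its images up to time $n$ are at most $C$ times longer. So it can be continued for a length $cC_1\epsilon$ in both directions without changing its word. If $C_1$ is large, it crosses $W'$. Hence $f^nx$ belongs to $\tilde\ell_\wa$. We conclude that
\[
\sum_\wa\den{\ell_\wa}\big(|\ell_\wa|-|\tilde\ell_\wa|\big)\le C_n\den\ell\,\epsilon^{1/10}.
\]
Using H\"older's inequality as before, we obtain
\[
\sum_\wa|u(\ell_\wa)-u(\tilde\ell_\wa)|\le C_n[u]_1\den\ell\,\kappa^N .
\]
The same bound holds for $\ell'$.

\emph{The matched parts.} The pairs $\tilde\ell_\wa$ and $\tilde\ell'_\wa$ have the same route during the last $N+n$ steps. Take points of these two curves with the same $r$, and let $x\in W$ and $x'\in W'$ be their preimages. The ratio of the two densities at these points is
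\[
\frac{g(x)}{g'(x')}\prod_{k<n}\frac{J(f^kx')}{J(f^kx)} .
\]
By the last assertion of Lemma~\ref{route}, the logarithm of the product is $O(\theta^N)$, and $d(x,x')\le C\theta^N$. By \eqref{srb} and $N$-closeness, the logarithm of the first factor is $O(\theta^{N/3})$. So there is $s_\wa>0$ with $|s_\wa-1|\le C\kappa^N$ such that $\tilde\ell_\wa$ and $s_\wa\tilde\ell'_\wa$ are $(N+n)$-close. Therefore
\[
|u(\tilde\ell_\wa)-u(\tilde\ell'_\wa)|\le\den{\ell_\wa}\big(\kappa^{N+n}[u]_2+C\kappa^N|u|_0\big).
\]
Summing over $\wa$ gives \eqref{LY2}.
\end{proof}

\begin{lemma}\label{compact}
Bounded subsets of $\B$ are totally bounded in the norm $|\cdot|_0$.
\end{lemma}

\begin{proof}
Fix $\epsilon$ and $N$. On a pair shorter than $3\epsilon$ we have $|u(\ell)|\le(3\epsilon)^\beta[u]_1\den\ell$. A longer pair can be shortened to one whose interval has endpoints in $\epsilon\mathbb Z$. This changes $u$ by at most $(2\epsilon)^\beta[u]_1\den\ell$.

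Apply Lemma~\ref{cells}(d) $N$ times. It shows that the shortened pairs have only finitely many routes during the last $N$ steps. Choose one pair $\ell_i$ for each interval and route that occur. Every shortened pair is $N$-close to a multiple of some $\ell_i$. Hence
\[
|u|_0\le C\max_i\frac{|u(\ell_i)|}{\den{\ell_i}}+C\epsilon^\beta[u]_1+\kappa^N[u]_2 ,
\]
and the lemma follows.
\end{proof}

The same approximation shows that every $u\in\B$ is $\Pi$-measurable. By \eqref{disint}, $u\mapsto\int u\,d\Pi$ is a bounded functional.

Fix $m$ so large that the first coefficient in \eqref{LY1} is at most $\vartheta^m/2$, and $Z_m\kappa^m\le\vartheta^m$. Equip $\B$ with the norm $\|u\|=|u|_0+[u]_1+c_*[u]_2$, where $c_*>0$ is small. Then
\begin{equation}\label{DF}
\|\R^mu\|\le\vartheta^m\|u\|+C|u|_0 .
\end{equation}
Hennion's theorem \cite{He} states that \eqref{DF} and the conclusion of Lemma~\ref{compact} bound the essential spectral radius of $\R^m$ by $\vartheta^m$. So the spectrum of $\R$ outside any disc of radius greater than $\vartheta$ consists of finitely many eigenvalues of finite multiplicity. They have modulus at most $Z$, because $|\R^nu|_0\le Z_n|u|_0$. By Lemma~\ref{recursion}, the spectral radius of $\R$ is exactly $Z$.

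\section{Survival probabilities and limiting distributions}\label{sec:spec}

By quasi-compactness there is $\vartheta_1<Z$ such that every $u\in\B$ has an expansion
\begin{equation}\label{expansion}
\R^nu=Z^n\sum_\alpha e^{i\alpha n}P_\alpha(n)+O(\vartheta_1^n).
\end{equation}
The sum is over the finitely many eigenvalues $Ze^{i\alpha}$ of modulus $Z$, and the $P_\alpha$ are polynomials with coefficients in $\B$. The leading coefficient of $P_\alpha$ is an eigenfunction with eigenvalue $Ze^{i\alpha}$.

For $u=u_1$ these polynomials are not all zero, by Lemma~\ref{recursion}. Let $K$ be their largest degree, and let $u_*$ be the coefficient of $n^K$ in $P_0$. By \eqref{corr},
\[
|\R^nu_\psi(\ell)|\le\sup|\psi|\cdot\R^nu_1(\ell).
\]
So the polynomials for $u_\psi$ also have degree at most $K$. Their coefficients of $n^K$ are the Ces\`aro limits of $e^{-i\alpha n}n^{-K}Z^{-n}\R^nu_\psi$. Consequently each of these coefficients is bounded in modulus by $\sup|\psi|\cdot u_*$. In particular,
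\[
u_*\ge0,\qquad u_*\ne0,\qquad\R u_*=Zu_* .
\]
Moreover, $u_*$ does not decrease when the arc of a pair is enlarged, since this is true of each $\R^nu_1$.

\begin{lemma}\label{positive}
We have $\int u_*\,d\Pi>0$.
\end{lemma}

\begin{proof}
Take a pair on which $u_*$ is positive. Since $[u_*]_1<\infty$, it has a subpair $\ell$ over an interval with rational endpoints such that $u_*(\ell)>0$. Since $[u_*]_2<\infty$, for large $N$ the function $u_*$ is positive on all pairs that are $N$-close to $\ell$. The manifold containing $\ell$ is typical. So the pairs that contain a multiple of such a pair have positive $\Pi$-measure, and $u_*$ is positive on them by monotonicity.
\end{proof}

\begin{lemma}\label{roots}
Let $u\in\B$ be nonzero, with $|u|\le Cu_*$ and $\R u=Ze^{i\alpha}u$. Then $e^{i\alpha}$ is a root of unity.
\end{lemma}

\begin{proof}
Normalize $u$ so that the supremum of $|u|/u_*$, over pairs with $u_*>0$, equals $1$. Fix an integer $l$ and put $F(z)=|z|(z/|z|)^l$, with $F(0)=0$. This function is Lipschitz and positively homogeneous, so $F\circ u\in\B$.

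Let $u_*(\ell)>0$. For the words of length $n$ with $u_*(\ell_\wa)>0$, put
\[
p_\wa=\frac{u_*(\ell_\wa)}{Z^nu_*(\ell)},\qquad
\zeta_\wa=e^{-i\alpha n}\frac{u(\ell_\wa)}{u_*(\ell_\wa)},\qquad
\zeta=\frac{u(\ell)}{u_*(\ell)} .
\]
Then $\sum p_\wa=1$, $|\zeta_\wa|\le1$ and $\sum p_\wa\zeta_\wa=\zeta$. Hence $\sum p_\wa|\zeta_\wa-\zeta|^2\le1-|\zeta|^2$. Choose $\ell$ with $|\zeta|$ close enough to $1$. Then $|F(\zeta)|>1/2$, and for every $n$ the number
\[
\sum_\wa p_\wa F(\zeta_\wa)=\frac{e^{-il\alpha n}\,\R^n(F\circ u)(\ell)}{Z^nu_*(\ell)}
\]
is within $1/4$ of $F(\zeta)$. This bounded sequence therefore has a nonzero Ces\`aro mean. By \eqref{expansion} applied to $F\circ u$, the number $Ze^{il\alpha}$ is an eigenvalue of $\R$. This holds for every $l$, and there are only finitely many eigenvalues of modulus $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}(i) and (ii)]
Let $p$ be a common order of all the roots of unity that occur in Lemma~\ref{roots}. By \eqref{corr} and \eqref{expansion}, for every Lipschitz $\psi$,
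\begin{equation}\label{asym}
\int_{\M_n}\psi\circ f^n\,d\mu=n^KZ^n\big(c_{n\bmod p}(\psi)+O(1/n)\big).
\end{equation}
The error is exponentially small if $K=0$. The numbers $c_j=c_j(1)$ are nonnegative. Their average is $\int u_*\,d\Pi$, which is positive by Lemma~\ref{positive}. Since $\mu(\M_n)$ is nonincreasing, $Zc_{j+1}\le c_j$. So if one $c_j$ vanished, all of them would. This proves (i), with $\rho=-\log Z$.

By \eqref{asym}, the measures $\mu_n$ converge weakly along each residue class to a probability $\nu_j$. We have $Y_n\le Cn^KZ^n$ by \eqref{expansion}. Iterating \eqref{rec} then gives $Z_n\le Cn^KZ^n\le C\mu(\M_n)$. Apply Lemma~\ref{cells}(c) to each descendant $\ell_\wa$. It shows that
\[
\mu_n\{x:\ d(x,E)<\epsilon\}\le C\epsilon^{1/10}\frac{Z_n}{\mu(\M_n)}\le C\epsilon^{1/10}.
\]
Hence $\nu_j(E)=0$, and so $\nu_j(H\cup S)=0$. The map $f$ and the indicator of $\M_1$ are continuous outside $E$. We may therefore pass to the limit in the identity
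\[
f_*(\mu_n|_{\M_1})=\frac{\mu(\M_{n+1})}{\mu(\M_n)}\,\mu_{n+1}.
\]
This proves (ii).
\end{proof}

\section{Completion of the proof of Theorem \ref{thm}}\label{sec:concl}

We first record two consequences of the theory of uniformly hyperbolic sets. They do not require \eqref{gap}. Let $\Gamma$ be a compact subset of the union of the cells whose boxes lie outside $H$. Put
\[
\Sigma_n(\Gamma)=\sum_\wa\sup\|D_xf^n\|^{-1}.
\]
Here the sum is over the words of length $n$ followed by some $x$ with $x,\dots,f^{n-1}x\in\Gamma$, and the supremum is over such $x$.

\begin{lemma}\label{hyp}
For every hole, $\overline\rho\le\rho_*$ and $\limsup\frac1n\log\Sigma_n(\Gamma)\le-\rho_*$.
\end{lemma}

\begin{proof}
Let $\nu$ be trapped. Its support $\Omega$ is a compact hyperbolic set, and $f$ is a $C^2$ diffeomorphism near it. For small $\delta$, the Bowen ball of order $n$ and radius $\delta$ around a point $x\in\Omega$ lies in $\M_n$. By the volume lemma \cite{BR}, its measure is at least $c_\delta\|D_xf^n\|^{-1}$. Summing over separated sets and using the variational principle \cite{Bo}, we get
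\[
\liminf\frac1n\log\mu(\M_n)\ge h(\nu)-\lambda(\nu).
\]
This proves the first inequality.

Now let $\Omega$ be the set of points whose entire orbit lies in $\Gamma$. If it is empty, then $\Sigma_n(\Gamma)=0$ for large $n$. Otherwise, note that $\Gamma$ meets only finitely many cells. By Lemma~\ref{route}, itineraries separate the points of $\Omega$. So $f|_\Omega$ is a subshift, and all its invariant measures are trapped. The variational principle gives $\lim\frac1m\log\Sigma_m(\Omega)\le-\rho_*$.

Fix $m$. By compactness there is $m'$ with the following property: if a word of length $m$ occurs in an orbit segment in $\Gamma$, at least $m'$ steps from both ends, then it occurs on $\Omega$. By (F1) and Lemma~\ref{route}, the values of $\|Df^m\|$ at points with the same word differ by at most a factor $C$. Cutting a long word into blocks of length $m$, we get
\[
\Sigma_n(\Gamma)\le C_m\big(C\,\Sigma_m(\Omega)\big)^{n/m}.
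\]
Let $n\to\infty$ and then $m\to\infty$.
\end{proof}

We also use the stability theorem of Keller and Liverani \cite{KL}, in the following form. Let the unit ball of $\B$ be totally bounded in $|\cdot|_0$. Let $P_\epsilon$, $\epsilon\ge0$, be bounded operators on $\B$ such that, for some $\alpha<M$ and all $j$,
\[
|P_\epsilon^ju|_0\le M^j|u|_0,\qquad
\|P_\epsilon^ju\|\le\alpha^j\|u\|+CM^j|u|_0,\qquad
\lim_{\epsilon\to0}\sup_{\|u\|\le1}|P_\epsilon u-P_0u|_0=0 .
\]
Then every eigenvalue of $P_0$ of modulus greater than $\alpha$ is a limit of eigenvalues of $P_\epsilon$.

\begin{proof}[Proof of Theorem~\ref{thm}(iii)]
By Lemma~\ref{hyp}, it is enough to prove that $Z\le e^{-\rho_*}$. Let $\ell^\epsilon$ be the subpair obtained by removing an arc of length $\epsilon$ from each end of $\ell$. Put $\mathcal T_\epsilon u(\ell)=u(\ell^\epsilon)$. This operator does not increase any of $|u|_0$, $[u]_1$, $[u]_2$, and
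\[
|\mathcal T_\epsilon u-u|_0\le(2\epsilon)^\beta[u]_1 .
\]
By \eqref{DF}, the operators $P_\epsilon=\R^m\mathcal T_\epsilon$ satisfy the hypotheses above with $\alpha=\vartheta^m$ and $M=Z_m$. So $P_\epsilon$ has an eigenvalue $z_\epsilon$ with $z_\epsilon\to Z^m$ as $\epsilon\to0$.

To compute $P_\epsilon^ju(\ell)$, we apply $f^m$ and trim all resulting curves, repeat this $j$ times, and sum $u$ over what remains. The nonempty terms correspond to distinct words of length $jm$. Let $x$ be a point of $\ell$ that is never trimmed away. For $1\le i\le j$, the point $f^{im}x$ is the centre of an arc of length $2\epsilon$ whose last $m$ preimages lie in cells. Apply Lemma~\ref{cells}(d) $m$ times, and then Lemma~\ref{cells}(a). We find $\epsilon'>0$, depending only on $\epsilon$ and $m$, such that $d(f^kx,E)\ge\epsilon'$ for all $k<jm$.

These points therefore lie in a compact set $\Gamma$ of the kind considered in Lemma~\ref{hyp}, and $\Gamma$ does not depend on $j$ or $\ell$. By (F1),
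\[
|P_\epsilon^ju|_0\le C\,\Sigma_{jm}(\Gamma)\,|u|_0 .
\]
Taking for $u$ an eigenfunction, we get $|z_\epsilon|\le e^{-m\rho_*}$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Lemma~\ref{hyp}, $\overline\rho\le\rho_*$. By Theorem~\ref{thm}, either $\underline\rho\ge\chi$ or $\underline\rho=\rho_*$. All three assertions follow.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{How to verify the hypothesis}

Since $\chi\ge\log\Lambda$, condition \eqref{gap} holds for every hole with $\underline\rho<\log\Lambda$. This covers sufficiently small holes, whose escape rates tend to zero \cite{DWY1,D}. The next criterion does not refer to the size of the hole.

\begin{corollary}\label{homoclinic}
Let $\gamma$ be a periodic orbit whose Lyapunov exponent equals $\chi$. Suppose that $\gamma$ and one orbit homoclinic to it avoid $H\cup S$. Then the conclusions of Theorem~\ref{thm} hold.
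\end{corollary}

\begin{proof}
Stable and unstable directions are transversal. So, by the Smale--Birkhoff theorem, $\gamma$ lies in a horseshoe that is disjoint from $H\cup S$. On this horseshoe the equilibrium state $\nu$ for the geometric potential is unique and has full support \cite{Bo}. It is therefore not the measure on $\gamma$, and $h(\nu)-\lambda(\nu)>-\chi$. Apply Corollary~\ref{cor}.
\end{proof}

\subsection{Holes that cover almost the whole boundary}

Let all scatterers be discs of the same radius, and let $\gamma$ be the orbit of period two across a narrowest gap. Up to a constant factor, $\|D_xf^n\|$ is bounded below by an entry of a product of the matrices
\[
\begin{pmatrix}1&\tau\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\2\K/\cos\phi&1\end{pmatrix}.
\]
These entries are smallest when $\tau=\tau_{\min}$ and $\phi=0$ at every step. So $\chi$ equals the Lyapunov exponent of $\gamma$ whenever $\gamma$ avoids the hole.

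Suppose that $\gamma$ has a nonsingular homoclinic orbit. This is the case, for example, when a third disc forms with the two discs of $\gamma$ an unobstructed three-disc system without eclipse. The collision points of these two orbits form a countable compact subset of $\partial Q$. By Corollary~\ref{homoclinic}, Theorem~\ref{thm} applies to \emph{every} hole that avoids this set. The part of the boundary that still reflects can have arbitrarily small length.

\begin{remark}\label{rem:sharp}
The escape rate formula can fail without \eqref{gap}. Take a nonsingular orbit $\gamma$ of period two such that, in the plane, each of its two collision points sees no other lift of either. Let $\partial Q\setminus G$ consist of two short open arcs that start at these points and lie on the same side of $\gamma$. Long surviving trajectories stay near $\gamma$, and $\gamma$ itself lies in $H$. So there is no trapped measure, and $\rho_*=\infty$. On the other hand, the points in the quadrant between the stable and unstable branches on the open side survive as long as they remain near $\gamma$. Hence $\overline\rho<\infty$.
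\end{remark}

\subsection{The Gaspard--Nicolis formula}

Consider a Sinai billiard with finite horizon on $\mathbb R^2/\mathbb Z^2$, and lift it to the cylinder $\mathbb R\times(\mathbb R/\mathbb Z)$. Let $X_n$ be the horizontal displacement after $n$ collisions. Under $\mu$, the process $X_{\lfloor nt\rfloor}/\sqrt n$ converges to a Brownian motion with variance $\sigma^2>0$ \cite{BSC}. The diffusion coefficient per collision is $\mathcal D=\sigma^2/2$.

Let the scatterers whose centres lie in the slab $[0,L]\times(\mathbb R/\mathbb Z)$ reflect, and let all others absorb. Since the horizon is finite, this system can be placed on a long torus. It is then a Sinai billiard whose hole consists of whole scatterers. This hole is not a small perturbation in the spectral sense, because its escape rate has the same order $L^{-2}$ as the diffusive relaxation rate of the closed table.

\begin{theorem}[Diffusion from escape]\label{thm:GN}
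For all large $L$ the slab satisfies \eqref{gap}, and
\[
\mathcal D=\lim_{L\to\infty}\frac{L^2}{\pi^2}\,\rho_L
=\lim_{L\to\infty}\frac{L^2}{\pi^2}\,\inf\{\lambda(\nu)-h(\nu):\ \nu\text{ is trapped in the slab}\}.
\]
\end{theorem}

\begin{proof}
Put $\Theta=\pi^2\mathcal D$. We take the cells and pairs of the slab to be lifts of those of the unit table. So the constants in Section~\ref{sec:geo} do not depend on $L$. Removing words only decreases $Z_m(\ell)$. Hence Lemma~\ref{short} for the closed unit table, and the proof of \eqref{rec}, give $m$ and $C$ independent of $L$ such that
\[
Z_{n+m}(\ell)\le\tfrac12Z_n(\ell)+CY_n(\ell).
\]
Fix $t\ge1$, and let $n$ be the multiple of $m$ closest to $tL^2$. Iteration gives
\begin{equation}\label{slab}
Z_n(\ell)\le2^{-n/m}+C\sum_{1\le i\le n/m}2^{-i}Y_{n-im}(\ell).
\end{equation}

Fix $\eta>0$. The coupling lemma \cite[\S7.5]{CM} couples the normalized measure of any pair with $|\ell|\ge\eta$ to $\mu$. Coupled orbits land on a common stable manifold after a time with exponential tails, uniformly in $\ell$. So the invariance principle holds uniformly for such pairs.

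A Brownian motion with variance $\sigma^2$ stays in $[0,1]$ up to time $t$ with probability at most $Ce^{-\Theta t}$. Also, $Y_k(\ell)\le|\ell|$ for all $k$. So \eqref{slab} gives, as $L\to\infty$,
\begin{equation}\label{slab2}
Z_n(\ell)\le C|\ell|\big(e^{-\Theta t}+o(1)\big)\quad\text{if }|\ell|\ge\eta,\qquad
Z_n(\ell)\le C\eta+o(1)\quad\text{if }|\ell|<\eta,
\end{equation}
with $C$ independent of $t$ and $\eta$. Letting $\eta\to0$, we get $\limsup_LZ_n\le Ce^{-\Theta t}$. By \eqref{PYZ}, $e^{-\underline\rho_L}\le Z\le Z_n^{1/n}$. Hence
\[
\liminf_{L\to\infty}L^2\underline\rho_L\ge\Theta-C/t .
\]

For the opposite bound, let $\ell$ be a pair of length at least $\eta$ in the middle third of the slab. By the invariance principle, for large $L$ a fraction at least $ce^{-\Theta t}$ of its mass survives $n$ collisions and ends in the middle third. By \eqref{slab2}, the descendants shorter than $\eta$ carry a fraction at most $C\eta e^{-\Theta t}$ of its mass. Choose $\eta$ so small that $C\eta<c/2$. Then a fraction at least $\frac c2e^{-\Theta t}$ ends on pairs of the same kind as $\ell$, and we can repeat the argument. This gives $\overline\rho_L\le(\Theta t+C)/n$, and so
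\[
\limsup_{L\to\infty}L^2\overline\rho_L\le\Theta+C/t .
\]

In particular $\overline\rho_L\to0$, while $\chi\ge\log\Lambda$ for all $L$. So \eqref{gap} holds for large $L$. Let $t\to\infty$ and apply Theorem~\ref{thm}(iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} V. Baladi and M. F. Demers, Thermodynamic formalism for dispersing billiards, \emph{J. Mod. Dyn.} 18 (2022).

\bibitem{Bo} R. Bowen, \emph{Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{BR} R. Bowen and D. Ruelle, The ergodic theory of Axiom A flows, \emph{Invent. Math.} 29 (1975).

\bibitem{BSC} L. A. Bunimovich, Ya. G. Sinai and N. I. Chernov, Statistical properties of two-dimensional hyperbolic billiards, \emph{Russian Math. Surveys} 46 (1991).

\bibitem{BS} L. A. Bunimovich and Y. Su, Back to boundaries in billiards, arXiv:2203.00785.

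\bibitem{BS2} L. A. Bunimovich and Y. Su, Maximal large deviations and slow recurrences in weakly chaotic systems, arXiv:2208.03603.

\bibitem{Can} G. Canestrari, Linear response for Sinai billiards with small holes, arXiv:2604.19671.

\bibitem{CM} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem{D} M. F. Demers, Escape rates and physical measures for the infinite horizon Lorentz gas with holes, \emph{Dyn. Syst.} 28 (2013).

\bibitem{DL1} M. F. Demers and C. Liverani, Projective cones for sequential dispersing billiards, \emph{Comm. Math. Phys.} 401 (2023).

\bibitem{DL2} M. F. Demers and C. Liverani, Recent progress in the application of transfer operators to dispersing billiards, arXiv:2606.10155.

\bibitem{DWY1} M. F. Demers, P. Wright and L.-S. Young, Escape rates and physically relevant measures for billiards with small holes, \emph{Comm. Math. Phys.} 294 (2010).

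\bibitem{DWY2} M. F. Demers, P. Wright and L.-S. Young, Entropy, Lyapunov exponents and escape rates in open systems, \emph{Ergodic Theory Dynam. Systems} 32 (2012).

\bibitem{DZ} M. F. Demers and H.-K. Zhang, Spectral analysis of the transfer operator for the Lorentz gas, \emph{J. Mod. Dyn.} 5 (2011).

\bibitem{ER} J.-P. Eckmann and D. Ruelle, Ergodic theory of chaos and strange attractors, \emph{Rev. Mod. Phys.} 57 (1985).

\bibitem{GB} P. Gaspard and F. Baras, Chaotic scattering and diffusion in the Lorentz gas, \emph{Phys. Rev. E} 51 (1995).

\bibitem{GN} P. Gaspard and G. Nicolis, Transport properties, Lyapunov exponents, and entropy per unit time, \emph{Phys. Rev. Lett.} 65 (1990).

\bibitem{He} H. Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens, \emph{Proc. Amer. Math. Soc.} 118 (1993).

\bibitem{HK} F. Hofbauer and G. Keller, Ergodic properties of invariant measures for piecewise monotonic transformations, \emph{Math. Z.} 180 (1982).

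\bibitem{KG} H. Kantz and P. Grassberger, Repellers, semi-attractors, and long-lived chaotic transients, \emph{Physica D} 17 (1985).

\bibitem{KL} G. Keller and C. Liverani, Stability of the spectrum for transfer operators, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 28 (1999).

\bibitem{LMD} C. Liverani and V. Maume-Deschamps, Lasota--Yorke maps with holes: conditionally invariant probability measures and invariant probability measures on the survivor set, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003).

\bibitem{LM} A. Lopes and R. Markarian, Open billiards: invariant and conditionally invariant probabilities on Cantor sets, \emph{SIAM J. Appl. Math.} 56 (1996).

\end{thebibliography}

\end{document}
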